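\documentclass[11pt, oneside]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb, amsmath, amsthm, mathtools}
\usepackage[margin=1.3in]{geometry}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{intro_thm}{Theorem}
\newtheorem{intro_cor}[intro_thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{oss}[lemma]{Remark}
\newtheoremstyle{TheoremNum}{0.2cm}{0.2cm}{\itshape}{}{}{.}{ }{\thmname{\bfseries #1}\thmnote{ \bfseries #3}}
\theoremstyle{TheoremNum}
\newtheorem{rec_thm}{Theorem}

\newcommand{\matR}{\mathbb{R}}
\newcommand{\matN}{\mathbb{N}}
\newcommand{\matE}{\mathbb{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\Hb}{\mathrm{H}_{\mathrm{b}}}
\newcommand{\Hmb}{\mathrm{H}_{\mathrm{mb}}}
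\newcommand{\Hcb}{\mathrm{H}_{\mathrm{cb}}}
\newcommand{\Linf}{\mathrm{L}^{\infty}}
\newcommand{\Linfw}{\mathrm{L}_{\mathrm{w}^*}^{\infty}}
\newcommand{\Ltwo}{\mathrm{L}^{2}}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\Homeo}{\operatorname{Homeo}}

\begin{document}

\title[Non-vanishing in every degree]{Non-vanishing of measurable bounded cohomology in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a measured groupoid is amenable as soon as its measurable bounded cohomology vanishes, for all coefficient modules, in a single positive degree. This is the converse, degree by degree, of the vanishing theorem of Sarti and Savini. In particular, the bounded cohomological dimension with coefficients of a locally compact second countable group is either zero or infinite.

For probability measure preserving actions of non-abelian free groups we obtain non-vanishing in every degree at least three, with arbitrary Hilbert coefficients. It follows that the real bounded cohomology of a non-abelian free group, and of any acylindrically hyperbolic group, is infinite dimensional in every degree at least two.
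\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivational background}

A theorem of Johnson \cite{Joh72} says that a group is amenable if and only if its first bounded cohomology vanishes for all dual Banach modules. In that case the cohomology vanishes in every positive degree. Sarti and Savini \cite{SS23} introduced the measurable bounded cohomology $\Hmb^\bullet(\calG,E)$ of a measured groupoid $\calG$. They identified it with twisted continuous bounded cohomology when $\calG$ comes from a group action \cite[Theorem 1]{SS23}, and they proved that it vanishes in positive degrees when $\calG$ is amenable \cite[Theorem 4]{SS23}. The theory was later extended to bundles of coefficients over $t$-discrete groupoids \cite{SS25}, and Hartnick and Sarti applied it to transverse groupoids \cite{HS25}. In degree one, converses to the vanishing theorem go back to Anantharaman-Delaroche and Renault, who use bundles of Banach spaces as coefficients \cite[Section 4.3]{ADR00}.

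Much less is known about the converse in higher degrees, even for groups. Monod \cite{Mon06} asked whether the bounded cohomological dimension, that is the supremum of the degrees in which some coefficient module has non-zero cohomology, can be different from $0$ and $\infty$. His induction along random embeddings, together with the theorem of Gaboriau and Lyons \cite{GL09}, reduces the question for countable groups to the free group $F_2$, and shows that the dimension of a non-amenable countable group is at least three.

The limit comes from what is known about $F_2$. The space $\Hb^n(F_2,\matR)$ is infinite dimensional for $n=2$, by Brooks' counting quasimorphisms \cite{Bro81}, and for $n=3$, by Soma's work on hyperbolic $3$-manifolds \cite{Som97}. Bestvina, Bromberg and Fujiwara treated uniformly convex coefficients in degree two \cite{BBF16}. For $n\geq4$ the natural candidates are cup products, and many of them are known to vanish \cite{BM18,Heu17,BF26}. Non-vanishing in degree four was announced by Kastenholz \cite{Kas25}, by a topological method unrelated to ours. The more recent paper of Bucher and Frigerio \cite{BF26} still records degree four as open for hyperbolic surfaces.

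\subsection{Amenability in a single degree}

Our first result turns the vanishing theorem of \cite{SS23} into a characterization of amenability in each degree. The groupoid is not assumed to be discrete, ergodic or measure preserving, and the coefficients are exactly those of \cite{SS23}.

\begin{intro_thm}\label{thm_amenability}
Let $\calG$ be a measured groupoid and let $n\geq1$. Then $\calG$ is amenable if and only if $\Hmb^n(\calG,E)=0$ for every measurable coefficient $\calG$-module $E$. If $\calG$ is not amenable, there is a single such module whose cohomology contains a class of positive seminorm in every positive degree.
\end{intro_thm}

Applied to a non-amenable locally compact second countable group $G$, the theorem gives a coefficient module with $\Hcb^n(G,E)\neq0$ for all $n\geq1$. Hence the bounded cohomological dimension of such a group is infinite, which answers Monod's question.

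The classes are explicit. Suppose that $\calG$ acts on a compact metrizable space $K$, and fix $o\in K$. Let $Z_n(K)$ be the space of signed measures on $K^n$ which are cycles for the simplicial boundary. Taking the boundary of the simplex $(g_0o,\ldots,g_no)$ defines a bounded $n$-cocycle $\omega_n$ with values in $Z_n(K)$. The class of $\omega_1$ is the usual obstruction to an invariant measure, in the spirit of Johnson's class. We show that no information is lost in higher degrees.

\begin{intro_thm}\label{thm_compact}
Let a measured groupoid $\calG$ act on a non-empty compact metrizable space $K$. If there is an invariant field of probability measures on $K$, then $[\omega_n]\in\Hmb^n(\calG,Z_n(K))$ vanishes for every $n\geq1$. Otherwise $[\omega_n]$ has positive seminorm for every $n\geq1$, and $\|[\omega_n]\|\geq1/(n-1)!$ for $n\geq3$.
\end{intro_thm}

\subsection{Free groups}

In Theorem \ref{thm_amenability} one cannot restrict to trivial, or even separable, coefficients (Remark \ref{remark_optimal}). For actions of free groups, however, any Hilbert module will do. We call \emph{reduced} cohomology the quotient by the subspace of classes with zero seminorm.

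\begin{intro_thm}\label{thm_free}
Let $F$ be a countable non-abelian free group acting on a standard probability space $(X,\mu)$ and preserving $\mu$. Let $E\neq0$ be a separable Hilbert coefficient $(F\ltimes X)$-module. For every $n\geq3$ there is a linear map $\Omega:\ell^\infty(\matN)\to\Hmb^n(F\ltimes X,E)$ such that
$$
\frac12\limsup_k|\alpha_k|\ \leq\ \|\Omega(\alpha)\|\ \leq\ \frac{(n+1)!}{2}\limsup_k|\alpha_k|\,.
$$
Both the reduced cohomology and the subspace of classes with zero seminorm have the dimension of the continuum. In particular this holds for $\Hb^n(F_2,\matR)$.
\end{intro_thm}

For $\Hb^3(F_2,\matR)$ the existence of non-zero classes with zero seminorm is due to Soma \cite{Som98}. Theorem \ref{thm_free} passes to other groups and groupoids by known results.

\begin{intro_cor}\label{cor_consequences}
Let $n\geq3$. Each of the following spaces has dimension at least that of the continuum:
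\begin{itemize}
\item[(i)] the reduced quotient of $\Hb^n(\Gamma,\matR)$, for an acylindrically hyperbolic group $\Gamma$;
\item[(ii)] the reduced quotient of $\Hmb^n(\Gamma\ltimes X,\matR)$, for a probability measure preserving action of a countable acylindrically hyperbolic group $\Gamma$;
\item[(iii)] $\Hmb^n(\calR,E)$, for a non-amenable ergodic treeable probability measure preserving countable equivalence relation $\calR$ and a separable Hilbert coefficient module $E\neq0$.
\end{itemize}
\end{intro_cor}

Part (i) was known in degree three by Frigerio, Pozzetti and Sisto \cite{FPS15}, and in degree two by Hull and Osin \cite{HO13}.

All these results rest on one finite construction. We produce families of cocycles, living on intervals of a finite ordered set, which are small in $\ell^1$ but whose primitives are large in $\ell^2$. The degree is raised by passing from an ordered set $I$ to the set of words indexed by $I$, and recording the positions at which words first differ. This device is borrowed from the stepping-up lemma of Erd\H{o}s and Hajnal in Ramsey theory \cite{EHR65}. The ordered set is then placed along a random word in the free group, or along a random walk in the groupoid.

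\vspace{5pt}
\paragraph{\textbf{Structure of the paper.}}
Section \ref{section_groupoids} fixes the notation and states the results on groupoids that we use. Section \ref{section_systems} contains the finite construction. In Section \ref{section_free} we prove Theorem \ref{thm_free} and Corollary \ref{cor_consequences}. Section \ref{section_amenability}, which does not depend on Section \ref{section_free}, contains the proofs of Theorems \ref{thm_compact} and \ref{thm_amenability}.

\section{Groupoids and their bounded cohomology}\label{section_groupoids}

All Banach spaces are real, and the terminology is that of \cite{SS23}. Let $\calG$ be a measured groupoid with unit space $X$, source $s$ and target $t$. In its measure class we fix a probability measure $\nu$ which is invariant under inversion. We set $\mu=t_*\nu=s_*\nu$ and disintegrate $\nu=\int\nu^x\,d\mu(x)$ along $t$. Nothing below is affected by an inessential contraction. By \cite{Hah78} and \cite[Theorem 5.1]{Ram71} we may therefore assume that $g\nu^{s(g)}$ is equivalent to $\nu^{t(g)}$ for every $g$, and that a given almost everywhere homomorphism into a Polish group is a Borel homomorphism.

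Let $\calG^{(n)}$ be the set of $n$-tuples with a common target, with the measure $\nu^{(n)}=\int(\nu^x)^{\otimes n}d\mu(x)$. A \emph{measurable coefficient $\calG$-module} is the dual $E$ of a separable Banach space on which $\calG$ acts isometrically with measurable orbital maps. An \emph{invariant $n$-cochain} is an element $\psi\in\Linfw(\calG^{(n+1)},E)$ such that
\begin{equation}\label{eq_invariance}
g\cdot\psi(g^{-1}g_0,\ldots,g^{-1}g_n)=\psi(g_0,\ldots,g_n)
\end{equation}
for $\nu^{(n+2)}$-almost every $(g,g_0,\ldots,g_n)$. With the homogeneous coboundary $\delta$, invariant cochains form a complex. Its cohomology is $\Hmb^\bullet(\calG,E)$, and it carries the quotient seminorm.

\begin{thm}[{\cite[Theorem 1, Theorem 4, Section 4]{SS23}}]\label{thm_SS}\leavevmode
\begin{itemize}
\item[(a)] If a locally compact second countable group $G$ acts on a Lebesgue space $X$, then $\Hmb^\bullet(G\ltimes X,E)\cong\Hcb^\bullet(G,\Linfw(X,E))$ isometrically. Here $G$ acts by $(g\cdot f)(x)=(g,g^{-1}x)\cdot f(g^{-1}x)$.
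\item[(b)] If $\calG$ is amenable, then $\Hmb^n(\calG,E)=0$ for all $n\geq1$ and all $E$.
\item[(c)] If $\calG$ is ergodic and $t$-discrete, and $U\subset X$ has positive measure, then $\Hmb^\bullet(\calG,E)\cong\Hmb^\bullet(\calG_{|U},E)$.
\end{itemize}
\end{thm}

Non-amenability will enter only through the failure of the fixed point property.

\begin{thm}[{\cite[Theorem 4.2.7]{ADR00}}]\label{thm_fixed_point}
Suppose that $\calG$ is not amenable. Then there are a separable measurable $\calG$-bundle $(B_x)_{x\in X}$ of Banach spaces and a measurable field of non-empty weak$^*$ compact convex subsets $A_x$ of the unit ball of $B_x^*$ with the following properties. We have $g\cdot A_{s(g)}=A_{t(g)}$ almost everywhere, and no measurable section $a(x)\in A_x$ satisfies $g\cdot a(s(g))=a(t(g))$ almost everywhere.
\end{thm}

Measurability of the field means that there is a sequence of weak$^*$ measurable sections whose values are dense in $A_x$ for almost every $x$.

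\section{Systems of cocycles on intervals}\label{section_systems}

In this section an \emph{$r$-cochain} on a finite set $J$ is an alternating function $J^{r+1}\to\matR$. When $J$ is totally ordered, this is the same as a function on increasing tuples. Every cocycle of positive degree on $J$ is a coboundary. We write $i\subset J$ when all the entries of a tuple $i$ lie in $J$.

An $r$-cochain $c$ on $J$ has two suspensions. The $(r+1)$-cochain $\Sigma c$ on $\{*\}\sqcup J$ and the $(r+2)$-cochain $\Sigma_\pm c$ on $\{-\}\sqcup J\sqcup\{+\}$ are the alternating functions determined by
$$
\Sigma c(*,i)=c(i)\,,\qquad \Sigma_\pm c(-,i,+)=c(i)\qquad(i\in J^{r+1})\,,
$$
and by the requirement that they vanish on tuples which miss one of the added points. We have $\delta\Sigma c=-\Sigma\delta c$ and $\delta\Sigma_\pm c=-\Sigma_\pm\delta c$. In particular suspensions of cocycles are cocycles.

\subsection{Stepping up}

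Let $I$ be a finite totally ordered set and let $(J_\lambda)_{\lambda\in\Lambda}$ be a finite family of non-empty intervals of $I$, with repetitions allowed. A \emph{family of $r$-cochains} is a collection $f=(f_\lambda)$, where $f_\lambda$ is an $r$-cochain on $J_\lambda$. For $p=1,2$ we put
$$
\|f\|_p\coloneqq\max_{i\in I^{r+1}}\Big(\sum_{\lambda\,:\,i\subset J_\lambda}|f_\lambda(i)|^p\Big)^{1/p}\,.
$$

\begin{defn}\label{def_system}
Let $m\geq1$ and $\varepsilon>0$. An \emph{$\varepsilon$-system of degree $m$} consists of $I$ and $(J_\lambda)$ as above, together with a family $c$ of $m$-cocycles such that $\|c\|_1\leq(m+1)!/2$ and
\begin{equation}\label{eq_system}
\|c-\delta f\|_2+\varepsilon\|f\|_2\geq1
\end{equation}
for every family $f$ of $(m-1)$-cochains.
\end{defn}

\begin{prop}\label{prop_systems}
For every $m\geq1$ and every $\varepsilon>0$ there is an $\varepsilon$-system of degree $m$.
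\end{prop}

\begin{proof}
We argue by induction on $m$.

\emph{Degree one.} Let $I=\{0,1\}^D$ with the lexicographic order, and let $\Lambda$ be the set of binary words of length less than $D$. Let $J_\lambda$ consist of the words with prefix $\lambda$. For $x\in J_\lambda$ let $h_\lambda(x)\in\{0,1\}$ be the digit following that prefix, and put $c_\lambda=\delta h_\lambda$. If $x\neq x'$ lie in $J_\lambda$, then $c_\lambda(x,x')$ is $\pm1$ when $\lambda$ is their longest common prefix and is $0$ otherwise. Thus $\|c\|_1=1$.

Choose $x\in I$ and $j\in\{0,\ldots,D-1\}$ uniformly and independently. Let $\lambda$ be the prefix of $x$ of length $j$, and obtain $x'$ from $x$ by changing digit $j+1$. For any family $f$ of $0$-cochains,
$$
\|c-\delta f\|_2\geq1-|f_\lambda(x)|-|f_\lambda(x')|\,.
$$
The pairs $(x,\lambda)$ and $(x',\lambda)$ have the same law, and $\matE|f_\lambda(x)|\leq\|f\|_2/\sqrt D$ by the Cauchy--Schwarz inequality. Hence \eqref{eq_system} holds with $\varepsilon=2/\sqrt D$.

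\emph{The new cocycles.} Let $c$ be an $\varepsilon$-system of degree $m$ on $I=\{1,\ldots,N\}$, and let $q\geq2$. Put $I'=\{1,\ldots,q\}^I$. For $y\neq y'$ in $I'$ let $d(y,y')$ be the largest index at which they differ, and order $I'$ by comparing the coordinates at that index.

The new labels are the pairs $(\lambda,\beta)$, where $J_\lambda=[l,l']$ and $\beta\in\{1,\ldots,q\}^{[l,N]}$. The set
$$
J'_{\lambda,\beta}\coloneqq\{y\in I'\,:\,y_i=\beta_i\text{ for all }i>l'\}
$$
is an interval of $I'$. Define $\pi_{\lambda,\beta}:J'_{\lambda,\beta}\to\{*\}\sqcup J_\lambda$ by sending $y$ to the largest $i\in J_\lambda$ with $y_i\neq\beta_i$, and to $*$ if there is no such $i$. Then
$$
c'_{\lambda,\beta}\coloneqq\pi_{\lambda,\beta}^*(\Sigma c_\lambda)
$$
is an $(m+1)$-cocycle on $J'_{\lambda,\beta}$.

Fix a tuple $(y^{(0)},\ldots,y^{(m+1)})$. If $c'_{\lambda,\beta}$ is defined and non-zero on it, then exactly one entry $y^{(j)}$ is sent to $*$. In that case $\beta=y^{(j)}|_{[l,N]}$ is determined by $\lambda$ and $j$. Every other entry $y^{(k)}$ is sent to $d(y^{(j)},y^{(k)})$, which does not depend on $\lambda$. So the labels corresponding to a given $j$ contribute at most $\|c\|_1$, and
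$$
\|c'\|_1\leq(m+2)\|c\|_1\leq(m+2)!/2\,.
$$

\emph{The lower bound.} Let $f'$ be a family of $m$-cochains on the intervals $J'_{\lambda,\beta}$. Choose $y\in I'$ uniformly. Given $y$, choose independently for each $i\in I$ a uniform point $y^i$ among those with $d(y,y^i)=i$. Thus $y^i$ agrees with $y$ above $i$, differs from it at $i$, and has independent uniform coordinates below $i$. Write $\lambda_y$ for the random label $(\lambda,y|_{[l,N]})$. The points $y$ and $y^i$, for $i\in J_\lambda$, lie in $J'_{\lambda_y}$, and $\pi_{\lambda_y}$ sends them to $*$ and $i$.

For a tuple $i\subset J_\lambda$, write $y^i$ for the tuple of the corresponding points. Define families on the intervals $J_\lambda$, of degrees $m-1$, $m$ and $m$, by
$$
f_\lambda(i)=-\matE\,f'_{\lambda_y}(y,y^i)\,,\qquad
e_\lambda(i)=\matE\,(c'-\delta f')_{\lambda_y}(y,y^i)\,,\qquad
u_\lambda(i)=\matE\,f'_{\lambda_y}(y^i)\,.
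$$
For a fixed $y$ the labels $\lambda_y$ are distinct. Jensen's inequality therefore gives $\|f\|_2\leq\|f'\|_2$ and $\|e\|_2\leq\|c'-\delta f'\|_2$. Since $c'_{\lambda_y}(y,y^i)=c_\lambda(i)$, expanding $\delta f'$ gives
$$
e=c-\delta f-u\,.
$$
To estimate $u$, fix $i_0<\dots<i_m$ and condition on $Y=(y^{i_0},\ldots,y^{i_m})$. The coordinate $y_{i_0}$ is then uniform among the $q-1$ symbols different from $(y^{i_0})_{i_0}$. If $i_0\in J_\lambda$, this coordinate is part of $\lambda_y$, so each value of $\lambda_y$ has conditional probability at most $1/(q-1)$. Consequently
$$
\sum_{\lambda\,:\,i\subset J_\lambda}|u_\lambda(i)|^2\leq\frac1{q-1}\,\matE\sum_{(\lambda,\beta)\,:\,Y\subset J'_{\lambda,\beta}}|f'_{\lambda,\beta}(Y)|^2\leq\frac{\|f'\|_2^2}{q-1}\,.
$$
Applying \eqref{eq_system} to $f$ we obtain
$$
1\leq\|c'-\delta f'\|_2+\big(\varepsilon+(q-1)^{-1/2}\big)\|f'\|_2\,.
$$
Since $\varepsilon$ and $q$ are arbitrary, the induction is complete.
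\end{proof}

\subsection{Adding two endpoints}

In both applications the ordered set acquires two more points and the degree rises by two. For $I=\{1,\ldots,N\}$ put $\bar I=\{0,\ldots,N+1\}$.

\begin{lemma}\label{lemma_endpoints}
Let $c$ be an $\varepsilon$-system of degree $m$ on $I$. Let $(\Phi_\lambda)_{\lambda\in\Lambda}$ be $(m+1)$-cochains on $\bar I$ with $\sum_\lambda\Phi_\lambda(\tau)^2\leq R^2$ for every tuple $\tau$. Suppose that, for each increasing $(m+1)$-tuple $i$ in $I$, the three vectors
$$
\big(\Phi_\lambda(i,N+1)\big)\,,\qquad\big(\Phi_\lambda(0,i)\big)\,,\qquad\big(c_\lambda(i)-\delta\Phi_\lambda(0,i,N+1)\big)\,,
$$
indexed by the $\lambda$ with $i\subset J_\lambda$, have Euclidean norms at most $\eta$, $\eta$ and $\kappa$. Then $\kappa+2\eta+\varepsilon R\geq1$.
\end{lemma}

\begin{proof}
For an $m$-tuple $i'\subset J_\lambda$ put $f_\lambda(i')=-\Phi_\lambda(0,i',N+1)$. Then $\|f\|_2\leq R$ and
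$$
\delta\Phi_\lambda(0,i,N+1)=\Phi_\lambda(i,N+1)+\delta f_\lambda(i)+(-1)^m\Phi_\lambda(0,i)\,.
$$
Hence $\|c-\delta f\|_2\leq\kappa+2\eta$, and \eqref{eq_system} applies.
\end{proof}

The next lemma is the form needed for groupoids. It says that bounded fillings of the boundaries of simplices cannot be both almost local and almost linear. We regard $\ell^1(\bar I^n)$ as a space of chains with the simplicial boundary $\partial=\sum_j(-1)^j\partial_j$, and we evaluate cochains on chains by linearity.

\begin{lemma}\label{lemma_fillings}
For every $n\geq3$ and $R>0$ there are $N\geq1$ and $\eta\in(0,1)$ with the following property. Suppose that to each increasing $n$-tuple $\tau$ in $\bar I$ we assign $q_\tau\in\ell^1(\bar I^n)$ such that $\partial q_\tau=\partial\tau$, $\|q_\tau\|\leq R$, and $|q_\tau|$ has mass at most $\eta$ outside $[\min\tau,\max\tau]^n$. Then for some increasing $(n+1)$-tuple $\sigma$ the cycle
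$$
u_\sigma\coloneqq\sum_{j=0}^n(-1)^jq_{\partial_j\sigma}
$$
has norm at least $1/(n-1)!$.
\end{lemma}

\begin{proof}
Put $m=n-2$, $C=(n-1)!/2$, $\eta=1/(8C)$ and $\varepsilon=1/(4C(1+R))$. Take an $\varepsilon$-system $c$ of degree $m$ on $I=\{1,\ldots,N\}$. Let $\hat c_\lambda$ be the pullback of $\Sigma_\pm c_\lambda$ under the map on $\bar I$ which fixes $J_\lambda$, sends the points below it to $-$, and sends the points above it to $+$. If $\hat c_\lambda$ is non-zero on a tuple, the smallest entry goes to $-$, the largest goes to $+$, and the others lie in $J_\lambda$. Hence $\sum_\lambda|\hat c_\lambda|\leq\|c\|_1\leq C$ on every tuple.

Choose $(n-1)$-cochains $\chi_\lambda$ on $\bar I$ with $\delta\chi_\lambda=\hat c_\lambda$. A cycle $u\in\ell^1(\bar I^n)$ is the boundary of its cone $[j]\otimes u$ over any $j\in\bar I$. Therefore
\begin{equation}\label{eq_cone}
\chi_\lambda(u)=\hat c_\lambda([j]\otimes u)\,,\qquad\sum_\lambda|\chi_\lambda(u)|\leq C\|u\|\,.
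\end{equation}
For increasing $\tau$ define $\Phi_\lambda(\tau)=\chi_\lambda(\tau-q_\tau)$. Then $\sum_\lambda|\Phi_\lambda(\tau)|\leq C(1+R)$, and for increasing $\sigma$ we have $\hat c_\lambda(\sigma)-\delta\Phi_\lambda(\sigma)=\chi_\lambda(u_\sigma)$. Note that $\hat c_\lambda(0,i,N+1)=c_\lambda(i)$ when $i\subset J_\lambda$.

Now let $\tau=(i,N+1)$ or $\tau=(0,i)$, where $i=(i_0,\ldots,i_m)$ is increasing. If $i\subset J_\lambda$, then $\hat c_\lambda$ vanishes on the tuples contained in $[\min\tau,\max\tau]$, because one of $-$ and $+$ is missed. Using \eqref{eq_cone} with $j=i_0$ we get $\sum_{\lambda:i\subset J_\lambda}|\Phi_\lambda(\tau)|\leq C\eta$. Lemma \ref{lemma_endpoints} gives
$$
1\leq C\max_\sigma\|u_\sigma\|+2C\eta+\varepsilon C(1+R)=C\max_\sigma\|u_\sigma\|+\tfrac12\,.\qedhere
$$
\end{proof}

\section{Free groups}\label{section_free}

Let $F$, $X$ and $E$ be as in Theorem \ref{thm_free}, let $n\geq3$ and put $m=n-2$. By Theorem \ref{thm_SS}(a) we have to study $\Hb^n(F,\Linf(X,E))$. Since $\mu$ is invariant, $F$ acts orthogonally on the Hilbert space $V=\Ltwo(X,E)$. The inclusion $\Linf(X,E)\subset V$ is equivariant and does not increase norms. We will prove upper bounds in $\Linf(X,E)$ and lower bounds in $V$. Fix a constant function $v$ of norm one. The reader interested in $\Hb^n(F_2,\matR)$ may take $V=\matR$ and $v=1$. Cochains on $F$ are not required to be alternating.

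\subsection{Counting cocycles}

Like Brooks' quasimorphisms, our cocycles are sums over the occurrences of a word. Choose a basis of $F$ containing letters $a$ and $b$, and consider its Cayley tree. A \emph{block} is a word
$$
W_r\coloneqq a^2b^rab\,,\qquad r\geq1\,.
$$
An \emph{occurrence} of a word in an oriented geodesic is a subpath which spells it in the given direction. The subword $a^2$ appears in a block only at the beginning, and a block ends with $b$. So no occurrence of a block starts in the interior of another one. Since no block is a proper prefix of another, \emph{distinct occurrences of blocks in an oriented geodesic have no common edge}.

For each $k\geq1$ fix a $2^{-k-1}$-system of degree $m$, with ordered set $I_k=\{1,\ldots,N_k\}$ and cocycles $(c_\lambda)_{\lambda\in\Lambda_k}$. For each $i\in I_k$ choose a set $U_{k,i}$ of $q_k\coloneqq4^{k+2}$ positive integers, in such a way that the sumsets $T_{k,i}=U_{k,i}+U_{k,i}$ are pairwise disjoint as $(k,i)$ varies. We say that $W_r$ has \emph{type} $(k,i)$ if $r\in T_{k,i}$.

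Let $\Theta_k$ be the finite set of pairs $\theta=(\lambda,(r_i)_{i\in J_\lambda})$ with $\lambda\in\Lambda_k$ and $r_i\in T_{k,i}$. Let $W_\theta$ be the product of the blocks $W_{r_i}$ in increasing order of $i$. For $h\in F$ define
$$
\pi_{\theta,h}:F\to\{-\}\sqcup J_\lambda\sqcup\{+\}
$$
as follows. First project to the nearest point of the segment $[h,hW_\theta]$. Then send $h$ to $-$ and $hW_\theta$ to $+$. Send an interior vertex to the index $i$ of the block containing the edge which leaves that vertex towards $hW_\theta$. Set
$$
\varphi_\theta(g_0,\ldots,g_n)\coloneqq\sum_{h\in F}\pi_{\theta,h}^*(\Sigma_\pm c_\lambda)(g_0,\ldots,g_n)\;h\cdot v\,.
$$

\begin{lemma}\label{lemma_bounded}
For every tuple $(g_0,\ldots,g_n)$ we have
$$
\sum_{k\geq1}\ \sum_{\theta\in\Theta_k}\ \sum_{h\in F}\big|\pi_{\theta,h}^*(\Sigma_\pm c_\lambda)(g_0,\ldots,g_n)\big|\leq\frac{(n+1)!}{2}\,.
$$
Each $\varphi_\theta$ is the coboundary of a bounded invariant cochain with values in $\Linf(X,E)$.
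\end{lemma}

\begin{proof}
In a non-zero term exactly one entry $g_j$ is sent to $-$, and exactly one entry $g_{j'}$ is sent to $+$. Fix the ordered pair $(j,j')$, for which there are $n(n+1)$ choices. The segment $[h,hW_\theta]$ is an occurrence of $W_\theta$ in the oriented geodesic $[g_j,g_{j'}]$. Each of the other $n-1$ entries projects to an interior vertex of this segment, and that vertex is also its projection to $[g_j,g_{j'}]$. The edge leaving this vertex towards $g_{j'}$ lies in at most one occurrence of a block. The types of these blocks thus determine $k$ and the images $i=(i_0,\ldots,i_m)$ of the other entries, independently of $\theta$ and $h$.

Given $\lambda$ with $i\subset J_\lambda$, there is at most one choice of $\theta$ and $h$. Indeed the segment must consist of the block already found for $i_0$, preceded by $i_0-\min J_\lambda$ adjacent blocks and followed by $\max J_\lambda-i_0$ adjacent blocks. So the pair $(j,j')$ contributes at most $\sum_{\lambda:i\subset J_\lambda}|c_\lambda(i)|\leq(n-1)!/2$. This proves the inequality.

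Write $c_\lambda=\delta f$ on $J_\lambda$. Then $\varphi_\theta$ is the coboundary of $-\sum_h\pi_{\theta,h}^*(\Sigma_\pm f)\,h\cdot v$. This cochain is invariant because $\pi_{\theta,gh}(gg')=\pi_{\theta,h}(g')$. In each of its non-zero terms $m\geq1$ entries project to the interior of the segment. By the argument above at most $n(n-1)$ terms are non-zero on a given tuple, so the cochain is bounded.
\end{proof}

\subsection{Lower bounds for primitives}

Let $\calT_k$ be the finite set of $(n+1)$-tuples of vertices lying on one of the segments $[e,W_{r_1}\cdots W_{r_{N_k}}]$, with $r_i\in T_{k,i}$. The only occurrences of blocks in such a segment are its $N_k$ factors, and there are none in the reversed segment. Hence
\begin{equation}\label{eq_disjoint}
\varphi_\theta=0\ \text{ on }\calT_k\qquad\text{for }\theta\in\Theta_{k'},\ k'\neq k\,.
\end{equation}
For a family $\Psi=(\Psi_\theta)_{\theta\in\Theta_k}$ of $V$-valued cochains, let $|\Psi|$ be the function $(\sum_\theta\|\Psi_\theta(\cdot)\|_V^2)^{1/2}$.

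\begin{lemma}\label{lemma_vector}
Let $\varphi=(\varphi_\theta)_{\theta\in\Theta_k}$. For every family $\Psi$ of bounded invariant $V$-valued $(n-1)$-cochains,
$$
\max_{\calT_k}|\varphi-\delta\Psi|+2^{-k}\sup|\Psi|\geq1\,.
$$
\end{lemma}

\begin{proof}
Write $N=N_k$, $R=\sup|\Psi|$ and $\kappa=\max_{\calT_k}|\varphi-\delta\Psi|$. For $i\in I_k$ choose $u_i,u_i'\in U_{k,i}$ uniformly and independently, and put $r_i=u_i+u_i'$. Consider the random vertices
$$
p_0=e\,,\qquad p_i=W_{r_1}\cdots W_{r_{i-1}}a^2b^{u_i}\quad(1\leq i\leq N)\,,\qquad p_{N+1}=W_{r_1}\cdots W_{r_N}\,.
$$
For $\lambda\in\Lambda_k$ let $\theta(\lambda)=(\lambda,(r_i)_{i\in J_\lambda})$. Let $h_\lambda$ be the starting point of the unique occurrence of $W_{\theta(\lambda)}$ in $[p_0,p_{N+1}]$. For an increasing $n$-tuple $\tau$ in $\{0,\ldots,N+1\}$, with corresponding tuple of vertices $p_\tau$, set
$$
\Phi_\lambda(\tau)\coloneqq\matE\,\big\langle\Psi_{\theta(\lambda)}(p_\tau),\,h_\lambda\cdot v\big\rangle\,.
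$$
We check the hypotheses of Lemma \ref{lemma_endpoints}. The labels $\theta(\lambda)$ are distinct, so $\sum_\lambda\Phi_\lambda(\tau)^2\leq R^2$ by Jensen's inequality. Fix an increasing tuple $i=(i_0,\ldots,i_m)$ in $I_k$. If $i\subset J_\lambda$, then
$$
\varphi_{\theta(\lambda)}(p_0,p_{i_0},\ldots,p_{i_m},p_{N+1})=c_\lambda(i)\;h_\lambda\cdot v\,.
$$
Thus $c_\lambda(i)-\delta\Phi_\lambda(0,i,N+1)$ is the expectation of $\langle(\varphi-\delta\Psi)_{\theta(\lambda)},h_\lambda\cdot v\rangle$ evaluated on this tuple. The corresponding vector has Euclidean norm at most $\kappa$.

Let $\tau=(i,N+1)$. The translated tuple $p_{i_0}^{-1}p_\tau$ does not depend on $u_{i_0}$. By invariance, neither do the numbers $\|\Psi_\theta(p_\tau)\|_V$ for $\theta\in\Theta_k$. On the other hand, if $i\subset J_\lambda$ and all variables except $u_{i_0}$ are fixed, then $\theta(\lambda)$ is uniform among $q_k$ values. Therefore
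$$
\sum_{\lambda\,:\,i\subset J_\lambda}\Phi_\lambda(\tau)^2\leq\matE\sum_{\lambda\,:\,i\subset J_\lambda}\|\Psi_{\theta(\lambda)}(p_\tau)\|_V^2\leq\frac{R^2}{q_k}\,.
$$
The same estimate holds for $\tau=(0,i)$, since then $p_\tau$ does not depend on $u'_{i_m}$. Lemma \ref{lemma_endpoints} gives $1\leq\kappa+(2q_k^{-1/2}+2^{-k-1})R=\kappa+2^{-k}R$.
\end{proof}

A choice of signs turns this family into a single cocycle.

\begin{lemma}\label{lemma_signs}
For each $k$ there is $\sigma\in\{\pm1\}^{\Theta_k}$ such that $\varphi^\sigma\coloneqq\sum_\theta\sigma_\theta\varphi_\theta$ satisfies
$$
\max_{\calT_k}\|\varphi^\sigma-\delta\psi\|_V+2^{-k}\|\psi\|_\infty\geq\tfrac12
$$
for every bounded invariant $V$-valued $(n-1)$-cochain $\psi$.
\end{lemma}

\begin{proof}
Otherwise, for each $\sigma$ there is $\psi^\sigma$ for which both summands are smaller than $1/2$. Let $\sigma$ be uniformly random and put $\Psi_\theta=\matE[\sigma_\theta\psi^\sigma]$. Then
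$$
\varphi_\theta-\delta\Psi_\theta=\matE[\sigma_\theta(\varphi^\sigma-\delta\psi^\sigma)]\,.
$$
The functions $\sigma\mapsto\sigma_\theta$ are orthonormal. Bessel's inequality, applied at each tuple, gives $2^{-k}\sup|\Psi|<1/2$ and $\max_{\calT_k}|\varphi-\delta\Psi|<1/2$. This contradicts Lemma \ref{lemma_vector}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_free}]
Let $\varphi^{(k)}$ be the cocycle given by Lemma \ref{lemma_signs}. For $\alpha\in\ell^\infty(\matN)$ put $\varphi_\alpha=\sum_k\alpha_k\varphi^{(k)}$. By Lemma \ref{lemma_bounded} this is an invariant cocycle with values in $\Linf(X,E)$, of norm at most $\frac{(n+1)!}2\sup_k|\alpha_k|$. Define $\Omega(\alpha)=[\varphi_\alpha]$. Each $\varphi^{(k)}$ is the coboundary of a bounded invariant cochain. So finitely many $\alpha_k$ can be set to zero without changing the class, and the upper bound follows.

By \eqref{eq_disjoint} we have $\varphi_\alpha=\alpha_k\varphi^{(k)}$ on $\calT_k$. Let $\psi$ be a bounded invariant $(n-1)$-cochain with values in $\Linf(X,E)$. When $\alpha_k\neq0$ we apply Lemma \ref{lemma_signs} to $\psi/\alpha_k$, and we obtain
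\begin{equation}\label{eq_lower}
\|\varphi_\alpha-\delta\psi\|_\infty+2^{-k}\|\psi\|_\infty\geq\tfrac12|\alpha_k|\qquad\text{for all }k\,.
\end{equation}
Letting $k\to\infty$ proves the lower bound. Thus $\ell^\infty/c_0$ embeds in the reduced cohomology.

If $\alpha\in c_0$, then $\Omega(\alpha)$ has zero seminorm. If $\Omega(\alpha)=0$, then \eqref{eq_lower} shows that $\alpha_k=O(2^{-k})$. Hence the sequences $(k^{-r})_k$, for $r>0$, give linearly independent classes with zero seminorm. Finally, the space of cochains has the cardinality of the continuum, which bounds both dimensions from above.
\end{proof}

\subsection{Main consequences}

\begin{proof}[Proof of Corollary \ref{cor_consequences}]
(i) An acylindrically hyperbolic group $\Gamma$ has a hyperbolically embedded subgroup $F_2\times K$ with $K$ finite \cite{Osi16}, \cite[Theorem 6.14]{DGO17}. By \cite[Corollary 2]{FPS15}, every exact bounded class of degree at least two on a hyperbolically embedded subgroup extends to the ambient group. Here exact means trivial in ordinary cohomology. Every class in $\Hb^n(F_2,\matR)$ is exact, and so is its pullback to $F_2\times K$. Hence the restriction $\Hb^n(\Gamma,\matR)\to\Hb^n(F_2,\matR)$ is onto. It does not increase seminorms, so it induces a surjection on reduced cohomology, and Theorem \ref{thm_free} applies.

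(ii) Integration is an equivariant left inverse of norm one for the inclusion $\matR\subset\Linf(X)$. By Theorem \ref{thm_SS}(a), $\Hb^n(\Gamma,\matR)$ embeds isometrically in $\Hmb^n(\Gamma\ltimes X,\matR)$.

(iii) By \cite{Gab00}, the cost $C$ of $\calR$ is greater than one, and the restriction of $\calR$ to a set $U$ of positive measure is treeable of normalized cost $1+(C-1)/\mu(U)$. Choose $U$ so that this number is an integer or infinite. By Hjorth's theorem \cite{Hjo06}, an ergodic treeable relation of cost $r\in\{2,3,\ldots,\infty\}$ is generated by a free action of the free group of rank $r$. We conclude by Theorem \ref{thm_SS}(c) and Theorem \ref{thm_free}.
\end{proof}

\section{Amenability}\label{section_amenability}

\subsection{Actions on compact spaces}

Let $K$ be a non-empty compact metrizable space. An \emph{action} of $\calG$ on $K$ is a Borel homomorphism $\calG\to\Homeo(K)$. The space $M(K^n)=C(K^n)^*$ of signed measures is then a measurable coefficient $\calG$-module. We write $[k_1,\ldots,k_n]$ for a Dirac mass, and we set $M(K^0)=\matR$.

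The boundary $\partial:M(K^n)\to M(K^{n-1})$ is the alternating sum of the pushforwards which forget one coordinate. For a probability measure $\xi$ on $K$ and $u\in M(K^n)$ we have
\begin{equation}\label{eq_cone_measures}
\partial(\xi\otimes u)=u-\xi\otimes\partial u\,.
\end{equation}
The kernel $Z_n(K)$ of $\partial$ in $M(K^n)$ is invariant and weak$^*$ closed. It is therefore the dual of a quotient of $C(K^n)$, and it is a measurable coefficient $\calG$-module.

\begin{defn}
Fix $o\in K$ and put $z_n(g_1,\ldots,g_n)=[g_1o,\ldots,g_no]$. This is an invariant $(n-1)$-cochain with values in $M(K^n)$. We define
$$
\omega_n\coloneqq\delta z_n=\partial z_{n+1}\,,
$$
which is an invariant $n$-cocycle with values in $Z_n(K)$.

A \emph{field} is a bounded weak$^*$ measurable map $\xi$ from $X$ to the positive measures on $K$. It is \emph{invariant} if $g\cdot\xi(s(g))=\xi(t(g))$ for almost every $g$.
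\end{defn}

\begin{prop}\label{prop_cube}
A non-amenable measured groupoid has an action on the Hilbert cube $Q=[-1,1]^\matN$ with no invariant field of probability measures.
\end{prop}

\begin{proof}
Let $(B_x)$ and $(A_x)$ be given by Theorem \ref{thm_fixed_point}. Choose measurable sections $e_j$ whose values are dense in the unit ball of $B_x$. The map $a\mapsto(\langle a,e_j(x)\rangle)_j$ identifies $A_x$ with a compact convex subset of $Q$. After discarding a null set, $x\mapsto A_x$ is a Borel map into the space of compact subsets of $Q$.

The set $A_x\times Q$ is compact, convex and infinite dimensional, and it embeds affinely in a Hilbert space. By Keller's theorem \cite{Kel31} it is homeomorphic to $Q$. Hence the Borel set
$$
\{(x,\phi)\in X\times C(Q,Q\times Q)\,:\,\phi\text{ is injective and }\phi(Q)=A_x\times Q\}
$$
has non-empty fibres over $X$. The Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec95} gives a selection $x\mapsto\phi_x$ which is Borel outside a null set.

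Let $g$ act on $Q$ by $\phi_{t(g)}^{-1}\circ(g\times\mathrm{id})\circ\phi_{s(g)}$. This is an almost everywhere homomorphism. Its evaluation at each point of $Q$ is measurable in $g$, and evaluations generate the Borel structure of $\Homeo(Q)$. So it defines an action. An invariant field of probability measures on $Q$ would push forward to invariant probability measures on the sets $A_x$. Their barycentres would form an invariant section, which is impossible.
\end{proof}

\subsection{Random walks}

Choose $x_0\in X$ with law $\mu$. Inductively choose $\gamma_j$ with law $\nu^{x_{j-1}}$, and put $x_j=s(\gamma_j)$ and $w_j=\gamma_1\cdots\gamma_j$. The sequence $(\gamma_j)$ is a stationary Markov chain. Since $\nu$ is symmetric, the law of $\gamma_1^{-1}$ given the later steps is $\nu^{x_1}$. By quasi-invariance, the law of $(w_1,\ldots,w_j)$ is equivalent to $\nu^{(j)}$. Thus a property which holds almost everywhere on $\calG^{(r)}$ holds almost surely on any $r$-tuple of the $w_j$ with distinct indices $j\geq1$.

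The \emph{overlap} of two finite positive measures on $K$ is
$$
\ov(\xi,\eta)\coloneqq\|\xi\wedge\eta\|=\inf\Big\{\int f\,d\xi+\int(1-f)\,d\eta\ :\ f\in C(K),\ 0\leq f\leq1\Big\}\,.
$$
It is homogeneous and invariant under homeomorphisms. By the formula, it is a Borel function, and random measures satisfy Jensen's inequality $\matE\ov(\xi,\eta)\leq\ov(\matE\xi,\matE\eta)$. The following lemma adapts Kesten's spectral argument \cite{Kes59}.

\begin{lemma}\label{lemma_overlap}
Suppose that every invariant field vanishes almost everywhere. For each $\varepsilon>0$ there is $L\geq1$ such that
$$
\matE\,\ov\big(\xi(x_0),\,w_L\cdot\eta(x_L)\big)\leq\varepsilon
$$
for all fields $\xi,\eta$ of measures of mass at most one.
\end{lemma}

\begin{proof}
Suppose that the inequality fails for $L=j+2\geq3$ and some $\xi,\eta$. Define $P\xi(x)=\int g\cdot\xi(s(g))\,d\nu^x(g)$. Translate both measures by $\gamma_1^{-1}$, and apply Jensen's inequality conditionally on $\gamma_2,\ldots,\gamma_{L-1}$. By stationarity we get
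\begin{equation}\label{eq_smoothed}
\varepsilon<\matE\,\ov\big(P\xi(x_0),\,w_j\cdot P\eta(x_j)\big)\,.
\end{equation}

Let $\rho=P\xi+P\eta$. Since $g\nu^{s(g)}$ is equivalent to $\nu^{t(g)}$, the measure $g\cdot\rho(s(g))$ is equivalent to $\rho(t(g))$. Put $H_x=\Ltwo(K,\rho(x))$. The operators
$$
U(g):H_{s(g)}\to H_{t(g)}\,,\qquad U(g)f=(f\circ g^{-1})\Big(\frac{d\,g\cdot\rho(s(g))}{d\rho(t(g))}\Big)^{1/2}\,,
$$
form an orthogonal representation of $\calG$, and $(U(g)f)^2\rho(t(g))=g\cdot(f^2\rho(s(g)))$. On the direct integral $\int^\oplus H_x\,d\mu(x)$ define
$$
Tf(x)=\int U(g)f(s(g))\,d\nu^x(g)\,.
$$
This is a contraction, and it is self-adjoint because $\nu$ is symmetric. It preserves positivity and the condition $\operatorname{ess\,sup}_x\|f(x)\|\leq1$.

Let $u=(dP\xi/d\rho)^{1/2}$ and $u'=(dP\eta/d\rho)^{1/2}$. The minimum of two non-negative numbers is at most their geometric mean. So the right-hand side of \eqref{eq_smoothed} is at most $\langle u,T^ju'\rangle\leq\|T^ju'\|$. The function $f=T^ju'+T^{j+1}u'$ therefore satisfies $\|f\|>\varepsilon$ and $\|f(x)\|\leq2$. By the spectral theorem,
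$$
\|f-Tf\|\leq\max_{|r|\leq1}|r|^j(1-r^2)\leq\frac2L\,,
$$
and hence
$$
\int\|f(t(g))-U(g)f(s(g))\|^2\,d\nu(g)=2\langle f-Tf,f\rangle\leq\frac8L\,.
$$
The field $\zeta_L=f^2\rho$ consists of measures of mass at most $4$, and its average mass is at least $\varepsilon^2$. By the Cauchy--Schwarz inequality,
$$
\int\|\zeta_L(t(g))-g\cdot\zeta_L(s(g))\|\,d\nu(g)\leq4\sqrt{8/L}\,.
$$

If the lemma were false, we would have such a field for every $L\geq3$. Let $\zeta$ be a weak$^*$ cluster point of the $\zeta_L$ in $\Linfw(X,M(K))=\mathrm{L}^1(X,C(K))^*$. It is a field of average mass at least $\varepsilon^2$. The map sending $\zeta$ to $g\mapsto\zeta(t(g))-g\cdot\zeta(s(g))$ is weak$^*$ continuous into $\Linfw(\calG,M(K))$, because $t_*\nu=s_*\nu=\mu$. So $\zeta$ is invariant, a contradiction.
\end{proof}

\subsection{Non-vanishing in every degree}

\begin{rec_thm}[\ref{thm_compact}]
Let a measured groupoid $\calG$ act on a non-empty compact metrizable space $K$. If there is an invariant field of probability measures on $K$, then $[\omega_n]\in\Hmb^n(\calG,Z_n(K))$ vanishes for every $n\geq1$. Otherwise $[\omega_n]$ has positive seminorm for every $n\geq1$, and $\|[\omega_n]\|\geq1/(n-1)!$ for $n\geq3$.
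\end{rec_thm}

\begin{proof}
Let $\xi$ be an invariant field of probability measures, evaluated at the common target of a tuple. By \eqref{eq_cone_measures}, $z_n-\xi\otimes\partial z_n$ takes values in $Z_n(K)$. It is an invariant primitive of $\omega_n$.

Suppose now that there is no such field. The invariant subsets of $X$ over which an invariant field of probability measures exists are closed under countable unions. So there is a largest one up to null sets, and its complement has positive measure. Restricting cochains to this complement does not increase norms, so we may replace $X$ by it. A non-zero invariant field can be normalized over the invariant set where it does not vanish. Hence every invariant field is now zero, and Lemma \ref{lemma_overlap} applies.

\emph{Degrees $n\geq3$.} Let $\psi$ be an invariant $(n-1)$-cochain with values in $Z_n(K)$, and put $\kappa=\|\omega_n-\delta\psi\|_\infty$. We must show that $\kappa\geq1/(n-1)!$. The cochain $p=z_n-\psi$ satisfies
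\begin{equation}\label{eq_p}
\partial p=\partial z_n\,,\qquad\|\delta p\|_\infty=\kappa\,,\qquad\|p\|_\infty\leq R\coloneqq1+\|\psi\|_\infty\,.
\end{equation}
Let $N$ and $\eta$ be given by Lemma \ref{lemma_fillings} for $n$ and $R$. Put $B=N+2+nR(N+2)^n$. Choose $\varepsilon>0$ with $(N+1)B\varepsilon<\eta$, and let $L$ be given by Lemma \ref{lemma_overlap}.

For $i\in\bar I=\{0,\ldots,N+1\}$ put $v_i=w_{1+i(L+1)}$. For an increasing $n$-tuple $\tau$ in $\bar I$ let $p_\tau=p(v_{\tau_1},\ldots,v_{\tau_n})$, and let $m_\tau$ be the sum of the $n$ marginals of $|p_\tau|$. For $0\leq i\leq N$ consider the random measures
$$
\xi_i^-=\sum_{j\leq i}[v_jo]+\sum_{\tau\subset[0,i]}m_\tau\,,\qquad
\xi_i^+=\sum_{j>i}[v_jo]+\sum_{\tau\subset[i+1,N+1]}m_\tau\,.
$$
Almost surely they have mass at most $B$.

Fix $i$, and put $l=1+i(L+1)$ and $l'=l+L$, so that $v_i=w_l$ and $v_{i+1}=w_{l'+1}$. The measure $w_l^{-1}\cdot\xi_i^-$ is a function of $\gamma_1,\ldots,\gamma_l$. By \eqref{eq_invariance}, the measure $w_{l'}^{-1}\cdot\xi_i^+$ is almost surely a function of the steps after $\gamma_{l'}$. By the Markov property, their conditional expectations given $\gamma_{l+1},\ldots,\gamma_{l'}$ have the form $\xi^-(x_l)$ and $\xi^+(x_{l'})$, for fields $\xi^\pm$ of mass at most $B$. Jensen's inequality, stationarity and Lemma \ref{lemma_overlap} give
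$$
\matE\,\ov(\xi_i^-,\xi_i^+)\leq\matE\,\ov\big(\xi^-(x_l),\,\gamma_{l+1}\cdots\gamma_{l'}\cdot\xi^+(x_{l'})\big)\leq B\varepsilon\,.
$$
We can therefore fix one path for which $\sum_{i=0}^N\ov(\xi_i^-,\xi_i^+)<\eta$, and for which the relations \eqref{eq_p} hold on all increasing tuples of the $v_i$.

By the Hahn decomposition there are Borel sets $D_i\subset K$, for $0\leq i\leq N$, with
$$
\xi_i^-(D_i)+\xi_i^+(K\setminus D_i)=\ov(\xi_i^-,\xi_i^+)\,.
$$
Put $D_{N+1}=\emptyset$, and define $\pi:K\to\bar I$ by $\pi(k)=\min\{i:k\notin D_i\}$. For $j\leq j'$ in $\bar I$,
$$
\{\pi\notin[j,j']\}\subset D_{j'}\cup\bigcup_{i<j}(K\setminus D_i)\,.
$$
So this set has measure less than $\eta$ for any positive measure which is dominated by $\xi_i^+$ for all $i<j$, and by $\xi^-_{j'}$ if $j'\leq N$. Taking $j=j'$ and the measure $[v_jo]$, we find $\pi(v_jo)=j$, since $\eta<1$. Taking the measure $m_\tau$, we find that the pushforward $q_\tau\in\ell^1(\bar I^n)$ of $p_\tau$ under $\pi$ has mass less than $\eta$ outside $[\min\tau,\max\tau]^n$.

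Pushforward commutes with $\partial$ and does not increase norms. Hence \eqref{eq_p} gives $\partial q_\tau=\partial\tau$, $\|q_\tau\|\leq R$, and $\|\sum_j(-1)^jq_{\partial_j\sigma}\|\leq\kappa$ for all increasing $\sigma$. By Lemma \ref{lemma_fillings}, $\kappa\geq1/(n-1)!$.

\emph{Degrees one and two.} It suffices to show that $\|[\omega_{n+1}]\|\leq(n+2)\|[\omega_n]\|$. For an invariant cochain $u$ with values in $Z_n(K)$ put
$$
Su(g_0,g_1,\ldots)=[g_0o]\otimes u(g_0,g_1,\ldots)\,.
$$
This is an invariant cochain of the same degree and norm, and $\partial Su=u$ by \eqref{eq_cone_measures}. Given $\psi$ as above, let $e=\omega_n-\delta\psi$ and $\psi'=z_{n+1}-\delta S\psi-Se$. Then $\partial\psi'=\omega_n-\delta\psi-e=0$, so $\psi'$ takes values in $Z_{n+1}(K)$. Moreover $\omega_{n+1}-\delta\psi'=\delta Se$ has norm at most $(n+2)\|e\|_\infty$.
\end{proof}

\begin{rec_thm}[\ref{thm_amenability}]
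Let $\calG$ be a measured groupoid and let $n\geq1$. Then $\calG$ is amenable if and only if $\Hmb^n(\calG,E)=0$ for every measurable coefficient $\calG$-module $E$. If $\calG$ is not amenable, there is a single such module whose cohomology contains a class of positive seminorm in every positive degree.
\end{rec_thm}

\begin{proof}
If $\calG$ is amenable, the vanishing is Theorem \ref{thm_SS}(b). If it is not, let it act on $Q$ as in Proposition \ref{prop_cube}. By Theorem \ref{thm_compact}, $[\omega_n]\in\Hmb^n(\calG,Z_n(Q))$ has positive seminorm for every $n\geq1$.

Let $E$ be the $\ell^\infty$-sum of the modules $Z_n(Q)$. It is the dual of the $\ell^1$-sum of their separable preduals, so it is a measurable coefficient $\calG$-module. The inclusion of each summand and the projection onto it are equivariant weak$^*$ continuous contractions. Hence $\Hmb^n(\calG,Z_n(Q))$ embeds isometrically in $\Hmb^n(\calG,E)$ for every $n$.
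\end{proof}

\begin{oss}\label{remark_optimal}
The modules $Z_n(Q)$ have separable preduals but are not separable, and this cannot be avoided. Monod \cite{Mon22} proved that the bounded cohomology of the non-amenable group $F_2\wr\mathbb{Z}$ vanishes in all positive degrees for every separable dual module. Thus Theorem \ref{thm_amenability} is false for that class of coefficients, and Theorem \ref{thm_free} does not extend to all groups containing $F_2$. Our results also leave open whether the real bounded cohomology of a group can be non-zero in only finitely many positive degrees without vanishing in all of them.
\end{oss}

\end{document}
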